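\documentclass{amsart}

\usepackage{amsthm,amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\fK}{\mathfrak{K}}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Nonlinear Mahler equations and a Picard theorem]{Nonlinear Mahler equations and a Picard theorem for power series with integer coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that a power series with integer coefficients of polynomial growth which satisfies any algebraic equation $P(z,F(z),F(z^k))=0$ is $k$-regular, and is $k$-automatic if its coefficients are bounded. Such criteria were known for linear Mahler equations, and they fail for nonlinear equations of order two. The proof rests on an inequality for the value distribution of integer power series, which also gives a defect relation: if a function is meromorphic in the unit disc, has integer Taylor coefficients and is not rational, then the sum of its Nevanlinna deficiencies is at most an absolute constant. In particular, the number of values it omits is bounded by an absolute constant.
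\end{abstract}

\maketitle

\section{Introduction}

Fix an integer $k\geqslant 2$. A power series $F(z)=\sum_{n\geqslant 0}f(n)z^n$ is {\em $k$-Mahler} if it solves a linear equation
\begin{equation}\label{lin}
a_0(z)F(z)+a_1(z)F(z^k)+\cdots+a_d(z)F(z^{k^d})=0
\end{equation}
with polynomial coefficients and $a_0a_d\neq 0$. It is {\em $k$-regular}, in the sense of Allouche and Shallit \cite{AS}, if the subsequences $(f(k^jn+r))_{n\geqslant 0}$ with $j\geqslant 0$ and $0\leqslant r<k^j$ span a finite-dimensional vector space, and it is {\em $k$-automatic} if there are only finitely many of these subsequences. Automatic series are regular, and regular series are Mahler \cite{Becker}.

The regular series can now be recognised among the solutions of \eqref{lin} in two ways. The first uses the equation. Becker \cite{Becker} showed that $a_0=1$ forces regularity, and Bell, Chyzak, Coons and Dumas \cite{BCCD} proved his conjectured converse: a $k$-regular series, divided by a suitable polynomial, satisfies an equation \eqref{lin} with $a_0=1$. The second uses the logarithmic Weil height $h$ of the coefficients. For a $k$-Mahler series with algebraic coefficients, Adamczewski, Bell and Smertnig \cite[Theorems 1.1 and 1.2]{ABS} proved that
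\begin{enumerate}
\item[(i)] if $h(f(n))=o(n)$, then $h(f(n))=O(\log^2 n)$;
\item[(ii)] $F(z)$ is $k$-regular if and only if $h(f(n))=O(\log n)$;
\item[(iii)] $F(z)$ is $k$-automatic if and only if $f$ takes finitely many values.
\end{enumerate}

Mahler's own programme was not confined to linear equations. In 1969 he proposed \cite{Mahler} to study the general equation of order one,
\begin{equation}\label{alg}
P(z,F(z),F(z^k))=0,\qquad P\in\C[z,X,Y]\setminus\{0\},
\end{equation}
which includes the modular equations of the $j$-invariant. Values of solutions were treated by Nishioka \cite{Nishioka} under restrictions on the degrees of $P$, and by Barr\'e-Sirieix, Diaz, Gramain and Philibert \cite{BDGP} in the case of $j$. The regularity criteria above do not reach \eqref{alg}, since their proofs start from the finite-dimensional $\C(z)$-space spanned by the series $F(z^{k^j})$. So one is led to ask: {\em can a nonlinear equation \eqref{alg} produce a slowly growing sequence of integers that is not regular?} We show that it cannot.

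\begin{theorem}\label{main}
Let $F(z)=\sum_{n\geqslant0}f(n)z^n$ be a solution of \eqref{alg} whose coefficients are algebraic integers. If $h(f(n))=O((\log n)^A)$ for some $A$, then $F(z)$ is $k$-Mahler. Moreover, $F(z)$ is $k$-regular if and only if $h(f(n))=O(\log n)$.
\end{theorem}

\noindent There is no condition on the degrees of $P$. When $h(f(n))=O(\log n)$, the theorem of \cite{BCCD} applies, so after division of $F(z)$ by a polynomial the equation \eqref{alg} can be replaced by a linear one with $a_0=1$. For sequences over a finite alphabet we obtain the following.

\begin{corollary}\label{auto}
If $f$ takes finitely many complex values and is not $k$-automatic, then $F(z)$ and $F(z^k)$ are algebraically independent over $\C(z)$.
\end{corollary}

\noindent By the theorem of Adamczewski and Bugeaud \cite{AB}, this applies for every $k$ to the digits of an irrational real algebraic number in any integer base.

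Behind Theorem \ref{main} lies a question of value distribution. Being holomorphic in the unit disc $\D$, the functions $F(z^{k^j})$ avoid the points at infinity of a tower of curves built from \eqref{alg}, and we have to bound the number of these points. Nevanlinna theory alone gives no such bound. For a meromorphic function in $\D$ with unbounded characteristic $T(r)$ and proximity functions $m(r,a)$, the deficiencies $\delta(a)=\liminf_{r\to1}m(r,a)/T(r)$ satisfy
$$\sum_a\delta(a)\leqslant 2+\liminf_{r\to1}\frac{-\log(1-r)}{T(r)};$$
see \cite[Chapter 2]{Hayman}, and \cite{Nadi} for recent bounds of this type. The last term may be infinite, and a universal covering map can omit any finite set of three or more values.

For a series with integer coefficients that converges in $\D$ and is not rational, more is known. By the P\'olya--Carlson theorem \cite{Carlson}, the unit circle is a natural boundary. Salem \cite{Salem} proved that the function comes arbitrarily close to every value, and Cantor \cite{Cantor} proved that its characteristic is unbounded, which implies that the omitted values form a set of capacity zero. We know of no earlier result showing that this set is even countable. The method that proves Theorem \ref{main} gives the following general statement.

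\begin{theorem}\label{defect}
There is an absolute constant $C_0$ with the following property. If $F(z)\in\Z[[z]]$ is the Taylor series of a meromorphic function in $\D$ that is not rational, then
$$\sum_{a\in\C\cup\{\infty\}}\delta(a)\leqslant C_0.$$
\end{theorem}

\begin{corollary}\label{picard}
Such a function takes every value infinitely often, with at most $C_0$ exceptions.
\end{corollary}

\noindent Here there is no functional equation and no growth condition, and the values need not be algebraic. Our constant is effective but very large. The Rogers--Ramanujan continued fraction shows that $C_0\geqslant 12$, so Nevanlinna's constant $2$ is not the right one.

Both theorems come from one determinant inequality, Proposition \ref{det}. The Taylor coefficients of a space of auxiliary functions give a nonzero integer determinant, which we compare with a determinant of values along a contour in $\D$. Where a function stays close to one value, many rows of the second determinant are nearly dependent. If this happens too often, the integer is smaller than $1$.

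Determinants of this kind were introduced in transcendence theory by Laurent \cite{Laurent}. The closest relatives of our inequality are the arithmetic holonomy bounds of Calegari, Dimitrov and Tang \cite{CDT} and of Bost and Charles \cite{BC}. Those bounds need a conformal radius greater than $1$, whereas all of our domains have conformal radius less than $1$. Our use of functions vanishing to high order at a point at infinity follows the proof of Siegel's theorem by Corvaja and Zannier \cite{CZ}.

Section \ref{prelims} establishes the determinant inequality and several lemmas. We prove Theorem \ref{main} and Corollary \ref{auto} in Section \ref{proof}, and test their hypotheses on examples in Section \ref{optimal}. Section \ref{defects} proves Theorem \ref{defect} and Corollary \ref{picard}; from the earlier sections it uses only Lemma \ref{cantor} and Proposition \ref{det}.

\section{Preliminaries}\label{prelims}

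We write $\nu(G)$ for the order at $z=0$ of a power series or Puiseux series $G$, and we put $\sigma G(z)=G(z^k)$. Norms and distances in $\C^n$ are Euclidean. The letter $K$ denotes a number field with ring of integers $\cO_K$. For an embedding $\tau:K\to\C$, the {\em conjugate} $G^\tau$ of $G\in K[[z]]$ is obtained by applying $\tau$ to the coefficients.

Cantor \cite{Cantor} showed that the Hankel determinants $H_n$ of a Taylor series of bounded characteristic in $\D$ satisfy $|H_n|^{1/n}\to0$. Taking norms and applying Kronecker's rationality criterion gives the form of his theorem that we use.

\begin{lemma}[Cantor \cite{Cantor}]\label{cantor}
If every conjugate of $G\in\cO_K[[z]]$ is meromorphic and of bounded characteristic in $\D$, then $G\in K(z)$.
\end{lemma}

Let ${\bf g}=(g_1,\ldots,g_N)$ consist of functions that are holomorphic in $\D$ and linearly independent over $\C(z)$. Let $S\geqslant1$ be an integer and put $M=NS$. The nonzero linear combinations of the $M$ functions $z^jg_i(z)$, $0\leqslant j<S$, have exactly $M$ different orders $n_1<\cdots<n_M$ at the origin. We let $\Delta$ be the determinant of the coefficients of $z^{n_1},\ldots,z^{n_M}$ in these $M$ functions. It is nonzero. We also set
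$${\bf R}(z):=S^{-1/2}(1,z,\ldots,z^{S-1})\otimes{\bf g}(z)\in\C^M.$$

\begin{proposition}\label{det}
Let $\Omega\ni0$ be a simply connected domain with closure in $\D$, and let $\rho$ be its conformal radius and $\omega$ its harmonic measure at $0$. Let $w$ be a positive function on $\partial\Omega$ with $\log w\in L^1(\omega)$ and $\|{\bf R}\|\leqslant w$. Suppose that we are given finitely many disjoint Borel sets $B\subseteq\partial\Omega$, and for each of them a subspace $V_B\subseteq\C^M$ and a number $\eta_B\geqslant0$ such that
$$\dist({\bf R}(z),V_B)\leqslant w(z)e^{-\eta_B}\qquad(z\in B).$$
Then
\begin{equation}\label{master}
\frac{\log|\Delta|}{M}\leqslant\int\log w\,d\omega+n_M\log\frac1\rho-\sum_B\eta_B\left(\omega(B)-\frac{\dim V_B}{M}\right)+2.
\end{equation}
\end{proposition}

\begin{proof}
Let $\psi:\D\to\Omega$ be conformal with $\psi(0)=0$ and $\psi'(0)=\rho$. The mean of $|\det(\zeta_i^{n_l})|^2$ over the torus $|\zeta_1|=\cdots=|\zeta_M|=1$ is $M!$. So we can fix a point of this torus at which $|\det(\zeta_i^{n_l})|^2\geqslant M!\geqslant(S/e)^M$.

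Let $D(\xi)$ be the determinant with rows ${\bf R}(\psi(\xi\zeta_i))$, $1\leqslant i\leqslant M$. It is bounded and holomorphic in $\D$. The functions $z^jg_i$ are obtained from functions of the form $z^{n_l}+O(z^{n_l+1})$ by a linear substitution of determinant $\Delta$. Hence the lowest term of $D(\xi)$ is
$$\pm S^{-M/2}\,\Delta\,\det(\zeta_i^{n_l})\,(\rho\xi)^{n_1+\cdots+n_M}.$$
Since $\rho<1$, Jensen's inequality gives
\begin{equation}\label{jensen}
\log|\Delta|-\frac M2-Mn_M\log\frac1\rho\leqslant\frac1{2\pi}\int_0^{2\pi}\log|D(e^{i\theta})|\,d\theta.
\end{equation}

For almost every $\xi$ on the unit circle, the radial limits $z_i=\psi(\xi\zeta_i)$ exist and lie on $\partial\Omega$. Let $m_B$ be the number of indices $i$ with $z_i\in B$. Split each row with $z_i\in B$ into its components along $V_B$ and orthogonal to $V_B$, and expand the determinant. There are at most $2^M$ terms, and a nonzero term uses the component along $V_B$ in at most $\dim V_B$ of the rows belonging to $B$. By Hadamard's inequality,
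$$\log|D(\xi)|\leqslant M\log2+\sum_{i=1}^M\log w(z_i)-\sum_B\eta_B(m_B-\dim V_B).$$
As $\xi$ runs over the circle, each $z_i$ is distributed according to $\omega$, so the mean of $m_B$ is $M\omega(B)$. Averaging and using \eqref{jensen} gives \eqref{master}.
\end{proof}

Let $\cR$ be the set of $G\in\cO_K[[z]]$ whose conjugates converge in $\D$ and satisfy
$$\log|G^\tau(z)|\leqslant\left(\log\frac3{1-|z|}\right)^A$$
for some $A$ depending on $G$. This is a ring which contains $\cO_K[z]$ and is stable under $\sigma$. It contains every series in $\cO_K[[z]]$ whose $n$-th coefficient has height $O((\log n)^A)$ for some $A$, since the conjugates of that coefficient are then at most $\exp O((\log n)^A)$ in modulus.

\begin{lemma}\label{ring}
Let $G$ belong to the fraction field of $\cR$.
\begin{enumerate}
\item[(a)] If $G$ is integral over $K(z)[\cR]$, then $qG\in\cR$ for some nonzero $q\in\cO_K[z]$.
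\item[(b)] If $G$ is algebraic over $K(z)$, then $G\in K(z)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), choose $q$ so that $qG$ is integral over $\cR$. The ring $\cO_K[[z]]$ is regular, hence integrally closed, so it contains $qG$. Each conjugate of $qG$ is meromorphic in $\D$, and its modulus exceeds by at most $1$ the largest modulus of a coefficient in its monic equation. Thus $qG\in\cR$. For (b), choose $q$ so that $qG$ is integral over $\cO_K[z]$. The conjugates of $qG\in\cR$ are then bounded in $\D$, so their coefficients tend to zero. Being algebraic integers, these coefficients are eventually zero.
\end{proof}

\begin{lemma}\label{polar}
Let $g$ and $\varphi$ belong to a function field of one variable, with $\varphi$ nonconstant. If the polar divisor of $g$ is at most that of $\varphi$, then $g^n+c_1(\varphi)g^{n-1}+\cdots+c_n(\varphi)=0$ for some polynomials $c_i$ over the constant field with $\deg c_i\leqslant i$.
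\end{lemma}

\begin{proof}
Take the characteristic polynomial of $g$ over the rational function field in $\varphi$. Its coefficients are polynomials because $g$ is finite wherever $\varphi$ is. The degree bounds hold because $g/\varphi$ is finite at the poles of $\varphi$.
\end{proof}

The next lemma controls the term $n_M$ in \eqref{master}. Estimates of this type are a standard part of Mahler's method, and we include a proof of the one we need.

\begin{lemma}\label{zero}
Let $F\in\overline\Q[[z]]$ satisfy \eqref{alg}.
\begin{enumerate}
\item[(a)] The coefficients of $F$ lie in a number field $K$.
\item[(b)] Suppose that $F$ is transcendental over $K(z)$, and let $g_1,\ldots,g_N\in K[[z]]$ be algebraic over $K(z,F)$. Every nonzero sum $\sum p_ig_i$, with $p_i\in K[z]$ of degree less than $S$, has order $O(S)$ at the origin. The implied constant depends only on $F$ and the $g_i$.
\end{enumerate}
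\end{lemma}

\begin{proof}
By linear algebra we may take $P$ to have algebraic coefficients. The series $F$ is algebraic over $\overline\Q(z,\sigma F)$, because $\sigma F$ is transcendental over $\overline\Q(z)$ whenever $F$ is. Using its minimal polynomial, we may assume that $\mu:=\nu(P_X(z,F,\sigma F))$ is finite, where $P_X=\partial P/\partial X$. If $G$ is a Puiseux series with $\mu<\nu(G-F)<\infty$, then $\nu(\sigma G-\sigma F)\geqslant2\nu(G-F)$, and Taylor's formula gives
\begin{equation}\label{hensel}
\nu(P(z,G,\sigma G))=\mu+\nu(G-F).
\end{equation}
In particular, no other solution of the equation agrees with $F$ to order greater than $\mu$. So an automorphism of $\overline\Q$ that fixes $f(0),\ldots,f(\mu)$ and the coefficients of $P$ also fixes $F$. This proves (a).

For (b), first let $Q\in K[z,X]$ be nonzero, of bounded degree in $X$ and of degree $O(S)$ in $z$. Write $Q=q(z)\prod(X-G)$, where $G$ runs over the Puiseux roots. Each $qG$ is integral over $K[z]$, and all of its branches have poles of order $O(S)$ at infinity. The same is therefore true of
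$$\beta:=\big(q(z)q(z^k)\big)^{\deg P}P(z,G,\sigma G).$$
Since $F$ is transcendental, $G\neq F$. If $\nu(G-F)>\mu$, then \eqref{hensel} shows that $\beta\neq0$ and $\nu(G-F)\leqslant\nu(\beta)$. The degree of $\beta$ over $\overline\Q(z)$ is bounded, so its norm is a nonzero polynomial of degree $O(S)$, and this norm has order at least $\nu(\beta)$. Thus $\nu(G-F)=O(S)$ for every root $G$, and $\nu(Q(z,F))=O(S)$.

Now fix a basis of $K(z,F,g_1,\ldots,g_N)$ over $K(z,F)$, and a common denominator $b\in K[z,F]$ for the matrices of multiplication by the $g_i$. Put $g=\sum p_ig_i$. The norm of $bg$ has the form $Q(z,F)$ with $Q$ as above. By the Cayley--Hamilton theorem it is divisible by $g$ in $K[[z]]$, and so $\nu(g)=O(S)$.
\end{proof}

Our last lemma is where slow growth enters. It says that a slowly growing subharmonic function is, at suitable heights, nearly constant on intervals that are much longer than their distance to the boundary.

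\begin{lemma}\label{flat}
Let $A$ and $b$ be positive integers. Let $u_1,\ldots,u_m$ be continuous nonnegative subharmonic functions in the upper half-plane, of period $2\pi b$, with $u_j(\theta+iy)=O(\log^A(2+1/y))$. Put $S_n=(n!)^{A+1}$ and
$$V_n=\sum_j\int_0^{2\pi b}\big(1+u_j(\theta+i/S_n)\big)\,d\theta.$$
Divide $[0,2\pi)$ into $S_{n-1}$ equal intervals $I$, and let $\mu_{j,I}$ be a median of $u_j(\theta+i/S_n)$ on $I$. Then, along an infinite sequence of integers $n$,
$$\sum_{j,I}\int_I|u_j(\theta+i/S_n)-\mu_{j,I}|\,d\theta=o(V_n).$$
\end{lemma}

\begin{proof}
Write $v_j(\theta)=1+u_j(\theta+i/S_n)$ and $H_n=\sum_j\int_0^{2\pi b}v_j\log v_j\,d\theta$. The growth condition gives $H_n=O(V_n\log n)$ and $H_n\leqslant n^{O(1)}$. The second bound implies that
\begin{equation}\label{slowH}
H_n-H_{n-1}\leqslant n^{-1/2}H_n
\end{equation}
for infinitely many $n$, and we keep only these $n$.

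Let $\Pi$ be the Poisson kernel of the half-plane at height $1/S_{n-1}-1/S_n$, and put $\bar v_j=\Pi*v_j$. By subharmonicity, $1+u_j(\theta+i/S_{n-1})\leqslant\bar v_j(\theta)$. Let $\lambda$ be the measure $\Pi(\theta-\theta')\,d\theta\,d\theta'$ on $[0,2\pi b]\times\mathbb R$. In the integrals below, $v_j$ is evaluated at $\theta'$ and $\bar v_j$ at $\theta$. Using periodicity, and then the inequality $x\log(x/y)-x+y\geqslant(\sqrt x-\sqrt y)^2$, we get
$$H_n-H_{n-1}\geqslant\sum_j\int\Big(v_j\log\frac{v_j}{\bar v_j}-v_j+\bar v_j\Big)d\lambda\geqslant\sum_j\int\frac{(v_j-\bar v_j)^2}{2(v_j+\bar v_j)}\,d\lambda.$$
By the Cauchy--Schwarz inequality and \eqref{slowH},
$$\sum_j\int|v_j-\bar v_j|\,d\lambda\leqslant2\sqrt{V_n(H_n-H_{n-1})}=o(V_n).$$
If $\theta$ and $\theta'$ lie in the same interval $I$, then $\Pi(\theta-\theta')\gg1/|I|$. Hence
$$\sum_{j,I}\frac1{|I|}\int_I\int_I|v_j(\theta')-\bar v_j(\theta)|\,d\theta'\,d\theta=o(V_n).$$
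The lemma follows, since a median minimises the $L^1$-distance to a constant.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proof}

Let $F$ be a solution of \eqref{alg} with algebraic integer coefficients of height $O((\log n)^A)$. By Lemma \ref{zero}(a), we have $F\in\cR$ for some number field $K$. If $F$ is algebraic over $K(z)$, then it is rational by Lemma \ref{ring}(b), and so it is $k$-Mahler. We therefore assume that $F$ is transcendental. By \eqref{alg}, the fields
$$L_n:=K(z)(F,\sigma F,\ldots,\sigma^nF)$$
are then finite extensions of $K(z,F)$.

Let $\fK$ be the algebraic closure of $K(z)$ in the field of Puiseux series over $\overline\Q$. Note that $\sigma$ is an automorphism of $\fK$. By Lemma \ref{ring}(b), the fields $L_n$ and $\fK$ are linearly disjoint over $K(z)$. Let $X_n$ be the smooth projective curve over $\fK$ with function field $\fK L_n$. Its {\em points at infinity} are the poles of $F,\ldots,\sigma^nF$. They form a finite nonempty set $\Sigma_n$, and the divisor $E_n:=\sum_{p\in\Sigma_n}p$ is defined over $K(z)$. An element of $L_n$ with no poles outside $\Sigma_n$ is integral over $K(z)[F,\ldots,\sigma^nF]$. So by Lemma \ref{ring}(a), each Riemann--Roch space $\cL(aE_n)$ has a basis in $L_n\cap\cR$.

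The main step is the following analogue of Siegel's theorem on integral points. What matters is that the bound does not depend on the genus.

\begin{proposition}\label{cusps}
For every $n$, the curve $X_n$ has fewer than $600$ points at infinity.
\end{proposition}

\begin{proof}
We drop the index $n$ and suppose that $|\Sigma|\geqslant600$. Fix an integer $a$ greater than twice the genus, and a basis ${\bf g}=(g_1,\ldots,g_N)$ of $\cL(aE)$ in $L\cap\cR$. By the Riemann--Roch theorem,
\begin{equation}\label{Nbig}
N\geqslant599a>160\pi a.
\end{equation}

For each $p\in\Sigma$, choose $\varphi_p\in\fK L$ with polar divisor $ap$. Choose also a basis $s_{p,1},\ldots,s_{p,N}$ of $\cL(aE)$ such that $s_{p,l}$ vanishes to order at least $4a$ at $p$ when $l>5a$. This is possible because such vanishing imposes at most $5a$ linear conditions. Write
\begin{equation}\label{expand}
{\bf g}=\sum_{l=1}^Ns_{p,l}\,{\bf c}_{p,l},\qquad{\bf c}_{p,l}\in\fK^N.
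\end{equation}
The functions
\begin{equation}\label{list}
1,\qquad\varphi_p,\qquad\varphi_p\varphi_{p'}\ \ (p\neq p'),\qquad s_{p,l},\qquad s_{p,l}\,\varphi_p^5\ \ (l>5a)
\end{equation}
belong to $\cL(aE)$, so they are $\fK$-linear combinations of the $g_i$. Also, Lemma \ref{polar} gives a monic equation for each $g_i$ in terms of $\sum_p\varphi_p$, whose polar divisor is $aE$. These relations and \eqref{expand} involve finitely many coefficients from $\fK$, which generate a finite extension $K'$ of $K(z)$.

We now turn these relations into inequalities. Put $z=e^{it}$. Let $Z\subset\C$ be a nonempty finite set containing the poles and branch points of all these coefficients, under all embeddings of $K$. Choose $y_0>0$ so that $Z$ does not meet the annulus $e^{-2y_0}<|z|<1$. For each $\tau:K\to\C$, a choice of branch embeds $K'$ in the field of meromorphic functions on the strip $0<\operatorname{Im}t<2y_0$. By linear disjointness, this combines with $G\mapsto G^\tau(e^{it})$ to give an embedding of $K'L$. All of the resulting functions have a common period $2\pi b$. We omit $\tau$ from the notation when it is fixed.

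Put $\varepsilon(t)=\min\{1/2,\dist(e^{it},Z)\}$, and write $U\lesssim V$ if $U\leqslant\varepsilon(t)^{-C}V$ for a constant $C$. Every branch of each of our coefficients is $\lesssim1$ for $|z|\leqslant2$. The integral of $\log(1/\varepsilon)$ over a period of a horizontal line is bounded independently of the line. From \eqref{list} and the monic equations we obtain, in the strip,
\begin{equation}\label{compare}
\|{\bf g}\|\lesssim\max_p\{1,|\varphi_p|\}\lesssim\|{\bf g}\|,\qquad|\varphi_p\varphi_{p'}|\lesssim\|{\bf g}\|\quad(p\neq p'),
\end{equation}
and
\begin{equation}\label{small}
|s_{p,l}|\lesssim\|{\bf g}\|,\qquad|s_{p,l}|\lesssim\|{\bf g}\|\max\{1,|\varphi_p|\}^{-5}\quad(l>5a).
\end{equation}

By \eqref{compare}, at each point all of the $|\varphi_p|$ other than the largest are $\lesssim1$. Let $q(z)$ be a high power of $\prod_{\zeta\in Z}(z-\zeta)$ multiplied by a small positive constant. We can arrange that $|q|\leqslant1$ in $\D$, that $|q\varphi_p|<1$ on the line $\operatorname{Im}t=y_0$, and that at each point at most one of the $|q\varphi_p|$ exceeds $1$. Define $u_p=\log^+|q\varphi_p|$ for $0<\operatorname{Im}t\leqslant y_0$, and $u_p=0$ above this line. These functions are subharmonic in the upper half-plane, and no two of them are positive at the same point. Below the line,
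\begin{equation}\label{sumu}
\sum_pu_p=\log\|{\bf g}\|+O(\log(1/\varepsilon)).
\end{equation}
If the power in $q$ is high enough, then $|q\varphi_p|\leqslant\|{\bf g}\|$, so the $u_p$ satisfy the growth condition of Lemma \ref{flat} for some integer $A$.

Apply that lemma to all of the $u_p^\tau$ together. Let $n$ now run through the sequence it provides, and write $S=S_n$ and $\ell=|I|=2\pi/S_{n-1}$. Set
$$T=\sum_\tau\frac1{2\pi}\int_0^{2\pi}\log\|{\bf g}^\tau(e^{i\theta-1/S})\|\,d\theta.$$
This increases with $S$, and it tends to infinity. For otherwise, since $1\lesssim\|{\bf g}\|$, all conjugates of the $g_i$ would have bounded characteristic, and the $g_i$ would be rational by Lemma \ref{cantor}.

Let $t_I$ be the midpoint of $I+i/S$, and discard the boundedly many intervals with $\dist(e^{it_I},Z)<10\ell$. The medians $\mu_{p,I}$ are $O((\log S)^A)$. So the discarded intervals contribute $o(1)$ to the sum below, and Lemma \ref{flat} together with \eqref{sumu} gives
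\begin{equation}\label{medians}
\sum_{\tau,p,I}\ell\,\mu^\tau_{p,I}=2\pi T+o(T).
\end{equation}
Since $S\ell=2\pi n^{A+1}$, we also have $5\mu_{p,I}\leqslant S\ell$ for large $n$.

We apply Proposition \ref{det} to ${\bf g}^\tau$ on the disc $|z|<e^{-1/S}$. For each remaining $I$ and each $p$ with $\mu_{p,I}>0$, let
$$B=\{e^{i\theta-1/S}:\theta\in I,\ u_p(\theta+i/S)\geqslant\mu_{p,I}\}.$$
These sets are disjoint, and $\omega(B)\geqslant\ell/(4\pi)$. The vector functions
$${\bf b}_l(t)=S^{-1/2}(1,e^{it},\ldots,e^{i(S-1)t})\otimes{\bf c}_{p,l}(t)$$
continue holomorphically to the disc $|t-t_I|\leqslant2\ell$. On this disc $\varepsilon(t)$ is comparable to $\varepsilon(t_I)$, and $\|{\bf b}_l\|\lesssim e^{2S\ell}$. By Cauchy's estimate, the first $\lceil3S\ell\rceil$ terms of the Taylor series of ${\bf b}_l$ at $t_I$ approximate it on $I+i/S$ with an error
$$\lesssim e^{2S\ell}4^{-3S\ell}\leqslant e^{-S\ell}.$$
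Let $V_B$ be spanned by these Taylor coefficients for $l\leqslant5a$. Then $\dim V_B\leqslant20aS\ell$ for large $n$, so \eqref{Nbig} gives
$$\omega(B)-\frac{\dim V_B}{M}\geqslant\frac\ell{8\pi}.$$
We have ${\bf R}=\sum_ls_{p,l}{\bf b}_l$ by \eqref{expand}, and $\|{\bf b}_l\|\lesssim1$ in the strip. Hence \eqref{small} shows that, on $B$,
$$\dist({\bf R},V_B)\lesssim\|{\bf g}\|\big(e^{-S\ell}+e^{-5u_p}\big)\lesssim\|{\bf g}\|\,e^{-5\mu_{p,I}}.$$
We may therefore take $\eta_B=5\mu_{p,I}$ and $w=\varepsilon^{-C}\|{\bf g}\|$, with $C$ independent of $n$. By Lemma \ref{zero}(b), $n_M\log(1/\rho)=n_M/S=O(1)$.

The determinants attached to the ${\bf g}^\tau$ are the conjugates of one nonzero element of $\cO_K$, so the sum of the logarithms of their moduli is nonnegative. Summing \eqref{master} over $\tau$ and using \eqref{medians}, we find
$$0\leqslant T-\frac5{8\pi}\sum_{\tau,p,I}\ell\,\mu^\tau_{p,I}+O(1)=-\frac T4+o(T).$$
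This is impossible, since $T\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The inclusion of $\fK L_n$ in $\fK L_{n+1}$ and the embedding $\sigma:\fK L_n\to\fK L_{n+1}$ induce finite surjective maps $\pi,\pi':X_{n+1}\to X_n$, the second being semilinear over $\fK$. Let $d_n$ and $d_n'$ be their degrees. By definition,
$$\Sigma_{n+1}=\pi^{-1}(\Sigma_n)\cup\pi'^{-1}(\Sigma_n).$$
Thus $|\Sigma_n|$ is nondecreasing, and by Proposition \ref{cusps} it is constant for $n\geqslant n_0$, say. For such $n$, both preimages equal $\Sigma_{n+1}$ and both maps are totally ramified over $\Sigma_n$. That is,
\begin{equation}\label{total}
\pi^*E_n=d_nE_{n+1}\quad\mbox{and}\quad\pi'^*E_n=d_n'E_{n+1}.
\end{equation}

We claim that $d_n=d_n'$ for $n\geqslant n_0$. For large $a$, there is a $G\in L_n\cap\cR$ whose polar divisor is exactly $aE_n$. Indeed, $\cL(aE_n)$ has no base points, and a vector space over $K(z)$ is not a finite union of proper subspaces. Put
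$$T(y)=\sum_\tau\int_0^{2\pi}\log^+|G^\tau(e^{i\theta-y})|\,d\theta.$$
The corresponding quantity for $\sigma G$ is $T(ky)$. By \eqref{total}, the functions $G^{d_n'}$ and $(\sigma G)^{d_n}$ have the same polar divisor on $X_{n+1}$. Applying Lemma \ref{polar} over $K(z)$ in both directions gives
$$d_n'T(y)=d_nT(ky)+O(1)\qquad(y\to0).$$
By Lemma \ref{cantor}, $T(y)$ increases to infinity as $y$ decreases to $0$. So $T(y)/T(ky)$ tends to $d_n/d_n'$, and this limit is at least $1$. It cannot exceed $1$, because $G\in\cR$ implies that $T(k^{-j})$ grows at most polynomially in $j$. This proves the claim.

Fix $n\geqslant n_0$. The field $\fK L_{n+2}$ is the compositum of $\fK L_{n+1}$ and $\sigma(\fK L_{n+1})$, both of which contain $\sigma(\fK L_n)$. At the places below a point of $\Sigma_{n+2}$, their ramification indices over $\sigma(\fK L_n)$ are $d_n'$ and $d_n$ respectively. By Abhyankar's lemma \cite[Theorem 3.9.1]{Stichtenoth}, the ramification index of a compositum in characteristic zero is the least common multiple of the two indices. Since $d_n=d_n'$, the extension $\fK L_{n+2}/\fK L_{n+1}$ is unramified at this point. It is also totally ramified there, so $d_{n+1}=1$, and then $d_{n+1}'=1$ too.

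Thus $\sigma$ is an automorphism of $\fK L_{n+1}$, and by \eqref{total} it preserves each of the finite-dimensional spaces $\cL(aE_{n+1})$. One of these contains $F$. So the series $\sigma^jF$ are linearly dependent over $\fK$, and hence over $K(z)$ by linear disjointness. As usual, a nontrivial relation among them can be brought to the form \eqref{lin} with $a_0\neq0$; see \cite[p.~273]{Becker}. Therefore $F$ is $k$-Mahler. The last assertion of the theorem now follows from statement (ii) of the Introduction and the fact that regular series are Mahler.
\end{proof}

\begin{proof}[Proof of Corollary \ref{auto}]
Suppose that $f$ takes finitely many values and that \eqref{alg} holds. Consider the $\Q$-algebra generated by these values and the coefficients of $P$, and invert in it the nonzero coefficients of $P$ and the differences of distinct values. The resulting algebra is finitely generated, so it has a homomorphism to $\overline\Q$. This homomorphism keeps the values distinct and $P$ nonzero. After multiplying by a common denominator, we may therefore assume that the values are algebraic integers. Then $F$ is $k$-Mahler by Theorem \ref{main}, and $k$-automatic by statement (iii) of the Introduction.
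\end{proof}

\section{Optimality of Theorem \ref{main}}\label{optimal}

Theorem \ref{main} does not extend to equations of order two, even for bounded coefficients. The series $\vartheta(z)=\sum_{n\in\Z}z^{n^2}$ satisfies the classical identities
$$\vartheta(z)+\vartheta(-z)=2\vartheta(z^4)\quad\mbox{and}\quad\vartheta(z)^2+\vartheta(-z)^2=2\vartheta(z^2)^2.$$
Eliminating $\vartheta(-z)$ gives
$$\vartheta(z)^2-2\vartheta(z)\vartheta(z^4)+2\vartheta(z^4)^2=\vartheta(z^2)^2.$$
The set of squares is not $2$-automatic \cite{MP}, so by (iii) the series $\vartheta(z)$ is not $2$-Mahler.

Nor can the growth condition be relaxed to $h(f(n))=O(n^\epsilon)$ with an $\epsilon>0$ independent of $k$. For $k\geqslant3$, consider the solution of
$$F(z)=z+F(z^k)^2,\qquad F(0)=0.$$
It has nonnegative integer coefficients and converges in $\D$. Since $x=1+x^2$ has no real solution, $F(r)\to\infty$ as $r\to1$. Iterating $\log F(r)=2\log F(r^k)+o(1)$ then gives $\log F(r)\asymp(1-r)^{-\beta}$, where $\beta=\log2/\log k<1$. So $h(f(n))$ is $O(n^\beta)$ but not $O(\log^2n)$, and by (i) the series is not $k$-Mahler.

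Two cases are left open by our argument. We do not know whether $h(f(n))\leqslant n^{o(1)}$ suffices in Theorem \ref{main}, and we have not treated coefficients with unbounded denominators.

\section{A defect relation for power series with integer coefficients}\label{defects}

In this section we prove Theorem \ref{defect}. With no growth condition, Lemma \ref{flat} is not available. Instead we adapt the contour in Proposition \ref{det} to the function, moving it inwards wherever the function is nearly constant.

With no functional equation, we also need a substitute for Lemma \ref{zero}. It is a function field form of Gelfond's transcendence criterion.

\begin{lemma}\label{gelfond}
Let $F\in\Q[[z]]$ be transcendental over $\Q(z)$, and let $N\geqslant2$. There are infinitely many $S$ such that $\nu(Q(z,F))\leqslant2NS$ for every nonzero $Q\in\Q[z,X]$ with $\deg_zQ<S$ and $\deg_XQ<N$.
\end{lemma}

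\begin{proof}
Suppose that for every large $S$ some $Q$ violates the inequality. Both $\nu(Q(z,F))$ and $w_S(Q):=N\deg_zQ+S\deg_XQ$ are additive on products, and $w_S(Q)<2NS$. So $Q$ has an irreducible factor $Q_S$ with $\nu(Q_S(z,F))>w_S(Q_S)$. Such a factor must involve $X$, and hence $w_S(Q_S)\geqslant S$.

The resultant of $Q_S$ and $Q_{S+1}$ with respect to $X$ has degree at most
$$\deg_zQ_S\deg_XQ_{S+1}+\deg_zQ_{S+1}\deg_XQ_S\leqslant\min\{w_S(Q_S),w_{S+1}(Q_{S+1})\}.$$
It lies in the ideal generated by $Q_S$ and $Q_{S+1}$, so its order at $0$ exceeds this minimum. It is therefore zero. Thus $Q_S$ is eventually independent of $S$, up to a scalar. Since $\nu(Q_S(z,F))>S$, we get $Q_S(z,F)=0$, a contradiction.
\end{proof}

For a pair ${\bf f}=(f_0,f_1)$ of holomorphic functions, write $W=f_0f_1'-f_0'f_1$.

\begin{lemma}\label{wronskian}
There is an absolute constant $c>0$ with the following property. If ${\bf f}$ is holomorphic in $|\zeta|<3$, with $\|{\bf f}\|\leqslant1$ and $|W|\leqslant\epsilon$, then there is a one-dimensional subspace $\Lambda\subset\C^2$ such that $\dist({\bf f}(\zeta),\Lambda)\leqslant4\pi\epsilon^c$ for $|\zeta|\leqslant1$.
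\end{lemma}

\begin{proof}
Let $\mu=|f_0(\zeta_0)|$ be the maximum of $|f_0|$ on $|\zeta|\leqslant1$. On that disc, ${\bf f}$ is within $\mu$ of the line $\{0\}\times\C$, so we may assume that $\mu>0$.

There are an absolute constant $C$ and a radius $R\in[1,2]$ such that $|f_0|\geqslant\mu^C$ on $|\zeta|=R$. To recall why, write $-\log|f_0|$ as a nonnegative harmonic function plus the sum of the Green functions $G(\zeta,\alpha)$ of the disc $|\zeta|<3$ over the zeros $\alpha$. Use Harnack's inequality for the first term. For the others, use $G(\zeta,\alpha)\leqslant G(|\zeta|,|\alpha|)$ and $\int_1^2G(R,|\alpha|)\,dR\ll3-|\alpha|\ll G(\zeta_0,\alpha)$.

On this circle $|(f_1/f_0)'|\leqslant\epsilon\mu^{-2C}$. Hence $|f_1-\gamma f_0|\leqslant4\pi\epsilon\mu^{-2C}$ there for some constant $\gamma$, and the maximum principle gives the same bound inside the circle. The better of the two lines gives the result with $c=1/(2C+1)$.
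\end{proof}

Now let $F$ be as in Theorem \ref{defect}. Write $F=f_1/f_0$, where $f_0$ and $f_1$ are holomorphic in $\D$ with no common zero and $f_0(0)=1$. Let $\langle\cdot\rangle_r$ denote the mean over $|z|=r$, and let $[x,a]\leqslant1$ be the chordal distance. We use the functions
$$T(r)=\langle\log\|{\bf f}\|\rangle_r,\qquad m(r,a)=-\langle\log[F,a]\rangle_r,\qquad F^\#=|W|/\|{\bf f}\|^2.$$
The first two differ from Nevanlinna's by bounded amounts, and the third is the spherical derivative. The first main theorem states that $m(r,a)+N(r,a)=T(r)+O(1)$, where $N(r,a)$ is the counting function, and that $N(r,a)\leqslant T(r)-\log[F(0),a]$. By Lemma \ref{cantor}, $T(r)\to\infty$. An algebraic function that is meromorphic in $\D$ has bounded characteristic, so $F$ is transcendental.

Fix distinct values $a_1,\ldots,a_J$, and put $\chi(x)=\prod_j[x,a_j]^{-1}\geqslant1$. From here on, implied constants may depend on $F$ and the $a_j$. The next lemma is a version of the lemma on the logarithmic derivative, proved by Ahlfors's method.

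\begin{lemma}\label{radius}
For every large $M$ there is an $r\in[e^{-1/M},1)$ such that $W$ has no zero on $|z|=r$ and
$$\big\langle\log^+\big(\chi(F)(F^\#/M)^2\big)\big\rangle_r=O(\log T(r)).$$
\end{lemma}

\begin{proof}
Put $x_0=1/M$, $T_i=T(e^{-x_i})$ and $x_{i+1}=x_i-1/(MT_i)$. We may assume that $T_0\geqslant8$. As long as $T_i$ at least doubles at each step, the $x_i$ stay above $3/(4M)$. So there is a first $i$ with $T_{i+1}\leqslant2T_i$. Put $R=e^{-x_{i+1}}$ and $\epsilon=1/(MT_i)$.

Both $\chi(a)$ and $\chi(a)\log[F(0),a]$ are integrable on the sphere. Integrating the bound for $N(R,a)$ against $\chi(a)$ and changing variables gives
$$\int_{|z|<R}\log\frac R{|z|}\;\chi(F)(F^\#)^2\,dA=O(T_i),$$
where $dA$ is area measure. For $x_i-\epsilon/2\leqslant\log(1/r)\leqslant x_i$ we have $\log(R/r)\geqslant\epsilon/2$. Hence
$$\langle\chi(F)(F^\#)^2\rangle_r=O(\epsilon^{-2}T_i)=O(M^2T(r)^3)$$
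for a set of such $r$ of positive measure. Choose one whose circle avoids the zeros of $W$, and use the concavity of $\log(1+x)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{defect}]
With $c$ from Lemma \ref{wronskian}, we fix the absolute constants
$$\kappa=2+64/c\quad\mbox{and}\quad N=\lceil1000\,e^{32001}\rceil.$$
Let $S\to\infty$ through the integers given by Lemma \ref{gelfond}, put $M=NS$, and take $r$ from Lemma \ref{radius}. Let $U$ and $H$ be the harmonic functions in $|z|<r$ with boundary values
$$U=\log\|{\bf f}\|+\tfrac12\log^+(F^\#/M),\qquad H=1+\log^+(M/F^\#).$$
On the boundary, $\log(|W|/M)=2U-H+1$. So throughout the disc,
\begin{equation}\label{UH}
\|{\bf f}\|\leqslant e^U,\qquad|W|\leqslant Me^{2U-H+1},\qquad H\geqslant1.
\end{equation}
Lemma \ref{radius} gives
\begin{equation}\label{means}
U(0)=T(r)+O(\log T(r)),\qquad\sum_jm(r,a_j)\leqslant2H(0)+O(\log T(r)).
\end{equation}
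We will show that
\begin{equation}\label{goal}
H(0)\leqslant4\kappa N\,U(0)+O(1).
\end{equation}
Since $T(r)\to\infty$, this and \eqref{means} give $\sum_j\delta(a_j)\leqslant8\kappa N$, which is the theorem with $C_0=8\kappa N$.

The mean $\langle\log|W|\rangle_r$ is bounded below, so $H(0)\leqslant2U(0)+\log M+O(1)$. This gives \eqref{goal} when $U(0)\geqslant\log M$. We may therefore assume that $H(0)=O(\log M)$.

We first construct the contour. Write $z=re^{it}$ with $t$ taken modulo $2\pi$, and put $y=\operatorname{Im}t=\log(r/|z|)$. For each $s=2\pi/2^l$, $l\geqslant0$, cut the band $4s\leqslant y\leqslant8s$ into closed squares of side $s$. If $Q$ is such a square, with centre $t_Q$, then $H$ is positive and harmonic in $|t-t_Q|<9s/2$. By Harnack's inequality,
\begin{equation}\label{harnack}
\max_QH\leqslant2\min_QH,\qquad\max_QH\leqslant7H(t)\quad\mbox{for }|t-t_Q|<3s.
\end{equation}

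The set $\{H\geqslant\kappa My\}$ contains the ring $0<y\leqslant1/(\kappa M)$. It lies in $y\leqslant1/20$ for large $M$, since Harnack's inequality in the whole disc gives $H=O((1+1/y)\log M)$. Let $\mathcal A$ be its connected component containing the ring, and call a square {\em deep} if it meets $\mathcal A$. Remove the deep squares from the disc $|z|<r$, and let $\Omega$ be the component of the origin in what remains. The deep squares together with $\{|z|\geqslant r\}$ form a closed connected set, so $\Omega$ is simply connected.

Let $\omega$ and $\rho$ be as in Proposition \ref{det}, and put $Y=\int y\,d\omega$. The mean value property of $\log|\psi(\xi)/\xi|$, where $\psi$ is the Riemann map, gives $\rho=re^{-Y}$. The area of $\Omega$ is at least $\pi\rho^2$, so its complement in $|z|<r$ has area at most $2\pi r^2Y$. A deep square of side $s$ has area at least $r^2s^2/2$ in the $z$-plane. Therefore
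\begin{equation}\label{area}
\sum_{Q\ \mathrm{deep}}s^2\leqslant4\pi Y.
\end{equation}

Each $z\in\partial\Omega$ lies both in a deep square and in a square that is not deep. The union of the two is connected, meets $\mathcal A$ and is not contained in $\mathcal A$. So it contains a point at which $H<\kappa My$. By \eqref{harnack}, it follows that $H\leqslant4\kappa My$ at $z$. Integrating against $\omega$ gives
\begin{equation}\label{HY}
H(0)\leqslant4\kappa MY.
\end{equation}

It remains to bound $MY$. We apply Proposition \ref{det} on $\Omega$ to
$${\bf g}=(f_0^{N-1},f_0^{N-2}f_1,\ldots,f_1^{N-1})=f_0^{N-1}\cdot(1,F,\ldots,F^{N-1}).$$
Multiplying all of the functions by a series with constant term $1$ changes neither the orders $n_l$ nor $\Delta$. So $\Delta$ is a nonzero integer, and $n_M\leqslant2M$ by the choice of $S$. In particular,
\begin{equation}\label{cost}
n_M\log(1/\rho)\leqslant2MY+2.
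\end{equation}

Let $\Theta$ be holomorphic in $|z|<r$ with $|\Theta|=e^U$. Let $Q$ be a deep square of side $s$, and put $\zeta=(t-t_Q)/s$. Some point of $Q$ has $H\geqslant4\kappa Ms$, so \eqref{harnack} gives $H\geqslant\kappa Ms/2$ on $|\zeta|<3$. By \eqref{UH}, the pair ${\bf f}/\Theta$ has norm at most $1$ there, and its Wronskian with respect to $\zeta$ has modulus at most
$$Ms\,e^{1-H}\leqslant e^{-(\kappa/2-1)Ms}.$$
By Lemma \ref{wronskian}, on $Q$ this pair is within $4\pi e^{-32Ms}$ of a fixed one-dimensional subspace. Monomials are Lipschitz on the unit ball, so ${\bf g}/\Theta^{N-1}$ is within $O(e^{-32Ms})$ of a fixed one-dimensional subspace $\Lambda_Q\subset\C^N$.

Put $j_Q=\lceil Ms/1000\rceil$. The $j$-th derivative of $S^{-1/2}(1,z,\ldots,z^{S-1})$ with respect to $t$ has norm at most $S^j$. So on $Q$, the first $j_Q$ terms of its Taylor series at $t_Q$ approximate it with an error of at most
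$$\frac{(Ss)^{j_Q}}{j_Q!}\leqslant\left(\frac{eSs}{j_Q}\right)^{j_Q}\leqslant\left(\frac{1000e}N\right)^{j_Q}\leqslant e^{-32Ms}.$$
Let $V_Q$ be the tensor product of the span of these Taylor coefficients with $\Lambda_Q$. Then $\dim V_Q\leqslant j_Q$. If $w=Ce^{(N-1)U}$ for a sufficiently large constant $C$, we have $\|{\bf R}\|\leqslant w$ everywhere and $\dist({\bf R},V_Q)\leqslant we^{-32Ms}$ on $Q$.

On $\partial\Omega$ we have $y\geqslant1/(\kappa M)$. So the deep squares that meet $\partial\Omega$ have $s\geqslant1/(8\kappa M)$ and are finite in number. Partition $\partial\Omega$ into Borel sets $B_Q\subseteq Q$ indexed by these squares, and take $\eta_Q=32Ms$. Since $y\leqslant8s$ on $Q$,
\begin{equation}\label{gain}
\sum_Q\eta_Q\,\omega(B_Q)\geqslant4MY.
\end{equation}
If $Ms\geqslant1000$, then $j_Q\leqslant Ms/500$. The other squares have $j_Q=1$ and lie in a bounded number of bands, and the sides of all the squares of one band add up to $8\pi$. Hence \eqref{area} gives
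\begin{equation}\label{rank}
\sum_Q\eta_Q\frac{\dim V_Q}M\leqslant\frac{32M}{500}\sum_Qs^2+O(1)\leqslant MY+O(1).
\end{equation}
Substituting \eqref{cost}, \eqref{gain} and \eqref{rank} in \eqref{master}, we obtain
$$0\leqslant(N-1)U(0)+2MY-4MY+MY+O(1).$$
Thus $MY\leqslant(N-1)U(0)+O(1)$. Together with \eqref{HY}, this proves \eqref{goal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{picard}]
If $F$ takes the value $a$ finitely often, then $N(r,a)$ is bounded as $r\to1$. Since $T(r)\to\infty$, the first main theorem gives $\delta(a)=1$. Now apply Theorem \ref{defect}.
\end{proof}

Finally, we justify the lower bound $C_0\geqslant12$. With $z=e^{2\pi i\tau/5}$, the Rogers--Ramanujan continued fraction is
$$z\prod_{n\geqslant1}(1-z^{5n})^{\left(\frac n5\right)}\in\Z[[z]],$$
where the exponent is the Legendre symbol. It identifies the modular curve $X(5)$ with the Riemann sphere; see \cite{Duke}. This curve has twelve cusps. The function takes one cusp value, namely $0$, only at $z=0$, and it omits the other eleven in $\D$. We do not know whether Theorem \ref{defect} holds with $C_0=12$.

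\begin{thebibliography}{99}

\bibitem{ABS} B.~Adamczewski, J.~Bell and D.~Smertnig, \emph{A height gap theorem for coefficients of Mahler functions}, J. Eur. Math. Soc. \textbf{25} (2023), 2525--2571.

\bibitem{AB} B.~Adamczewski and Y.~Bugeaud, \emph{On the complexity of algebraic numbers. I. Expansions in integer bases}, Ann. of Math. (2) \textbf{165} (2007), 547--565.

\bibitem{AS} J.-P.~Allouche and J.~Shallit, \emph{The ring of $k$-regular sequences}, Theoret. Comput. Sci. \textbf{98} (1992), 163--197.

\bibitem{BDGP} K.~Barr\'e-Sirieix, G.~Diaz, F.~Gramain and G.~Philibert, \emph{Une preuve de la conjecture de Mahler--Manin}, Invent. Math. \textbf{124} (1996), 1--9.

\bibitem{Becker} P.-G.~Becker, \emph{$k$-regular power series and Mahler-type functional equations}, J. Number Theory \textbf{49} (1994), 269--286.

\bibitem{BCCD} J.~P.~Bell, F.~Chyzak, M.~Coons and P.~Dumas, \emph{Becker's conjecture on Mahler functions}, Trans. Amer. Math. Soc. \textbf{372} (2019), 3405--3423.

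\bibitem{BC} J.-B.~Bost and F.~Charles, \emph{Quasi-projective and formal-analytic arithmetic surfaces}, arXiv:2206.14242.

\bibitem{CDT} F.~Calegari, V.~Dimitrov and Y.~Tang, \emph{The unbounded denominators conjecture}, J. Amer. Math. Soc. \textbf{38} (2025), 627--702.

\bibitem{Cantor} D.~G.~Cantor, \emph{Power series with integral coefficients}, Bull. Amer. Math. Soc. \textbf{69} (1963), 362--366.

\bibitem{Carlson} F.~Carlson, \emph{\"Uber Potenzreihen mit ganzzahligen Koeffizienten}, Math. Z. \textbf{9} (1921), 1--13.

\bibitem{CZ} P.~Corvaja and U.~Zannier, \emph{A subspace theorem approach to integral points on curves}, C. R. Math. Acad. Sci. Paris \textbf{334} (2002), 267--271.

\bibitem{Duke} W.~Duke, \emph{Continued fractions and modular functions}, Bull. Amer. Math. Soc. (N.S.) \textbf{42} (2005), 137--162.

\bibitem{Hayman} W.~K.~Hayman, \emph{Meromorphic functions}, Clarendon Press, Oxford, 1964.

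\bibitem{Laurent} M.~Laurent, \emph{Sur quelques r\'esultats r\'ecents de transcendance}, Ast\'erisque \textbf{198--200} (1991), 209--230.

\bibitem{Mahler} K.~Mahler, \emph{Remarks on a paper by W.~Schwarz}, J. Number Theory \textbf{1} (1969), 512--521.

\bibitem{MP} M.~Minsky and S.~Papert, \emph{Unrecognizable sets of numbers}, J. Assoc. Comput. Mach. \textbf{13} (1966), 281--286.

\bibitem{Nadi} S.~Nadi, \emph{Sharp deficiency bounds for meromorphic functions in the unit disc}, arXiv:2609.05835.

\bibitem{Nishioka} Ku.~Nishioka, \emph{On a problem of Mahler for transcendency of function values}, J. Austral. Math. Soc. Ser. A \textbf{33} (1982), 386--393.

\bibitem{Salem} R.~Salem, \emph{Power series with integral coefficients}, Duke Math. J. \textbf{12} (1945), 153--172.

\bibitem{Stichtenoth} H.~Stichtenoth, \emph{Algebraic function fields and codes}, second ed., Graduate Texts in Mathematics, vol. 254, Springer, Berlin, 2009.

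\end{thebibliography}

\end{document}
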